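\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title[Independent sets and colorings of $K_r$-free graphs]{Independent sets and colorings of $K_r$-free graphs:\\ the optimal dependence on $r$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The conjectures of Ajtai, Erd\H{o}s, Koml\'os, and Szemer\'edi and of Alon, Krivelevich, and Sudakov, recently proved by OpenAI, state that excluding a fixed subgraph improves the greedy bounds on the independence and chromatic numbers by a logarithmic factor. We determine how this improvement depends on the excluded graph. Every $K_r$-free graph of maximum degree $\Delta$ has chromatic number $O(\Delta\log r/\log\Delta)$, and every $n$-vertex $K_r$-free graph of average degree $d$ has an independent set of size $\Omega(n\log d/(d\log r))$. The implied constants are absolute, and both bounds are tight whenever the degree is at least $r$. For fixed $r$ and large $d$, the best previous bound had $r$ in place of $\log r$.

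For an arbitrary fixed graph $F$ with $\chi(F)\ge3$ and large degree, we prove the same bounds for $F$-free graphs with $r=\chi(F)$, and show that they are again tight. In particular, the optimal constant in the Alon--Krivelevich--Sudakov conjecture is $\Theta(\log\chi(F))$. The main new tool is an inequality between partition functions which allows dense pieces of the graph to be replaced by soft constraints.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

An $n$-vertex graph $G$ with average degree $d$ and maximum degree $\Delta$ satisfies $\alpha(G)\ge n/(d+1)$ and $\chi(G)\le\Delta+1$. For triangle-free graphs, both bounds can be improved by a logarithmic factor \cite{AKS80,Sh83,Joh,Molloy}. To discuss other forbidden subgraphs $F$, let $c_1(F)$ be the supremum of the constants $c_1$, and $c_2(F)$ the infimum of the constants $c_2$, for which
\[
\alpha(G)\ge c_1\frac{n\log d}{d}\qquad\text{and}\qquad \chi(G)\le c_2\frac{\Delta}{\log\Delta}
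\]
hold for all $F$-free graphs of average degree at most $d$, respectively maximum degree at most $\Delta$, once $d$ and $\Delta$ are large. Ajtai, Erd\H{o}s, Koml\'os, and Szemer\'edi \cite{AEKS} conjectured that $c_1(F)>0$ for every $F$, and Alon, Krivelevich, and Sudakov \cite{AKS99} that $c_2(F)<\infty$. Anderson, Bernshteyn, and Dhawan \cite{ABD} asked whether $c_2(F)$ is even bounded independently of $F$.

Dhawan, Janzer, and Methuku \cite{DJM} proved both conjectures for $3$-colorable $F$, with $c_1(F)\ge1$ and $c_2(F)=O(|V(F)|^6)$. Deng, Tang, and Yang \cite{DTY} have since improved the latter bound to $c_2(F)\le1$. Both conjectures were proved in full by OpenAI \cite{OAI1,OAI2}, with constants depending on the forbidden graph. Kang \cite{Kang} refined the argument to $\alpha(G)=\Omega(n\log d/(rd))$ for $K_r$-free graphs, and Davies, Dhawan, Methuku, Nguyen, and Seo \cite{DDMNS} extended this bound to fractional colorings with local demands. These estimates do not improve on the greedy bound once $r\ge\log d$. In that range the best results are due to Bansal, Gupta, and Guruganesh \cite{BGG} and to Bonamy, Kelly, Nelson, and Postle \cite{BKNP}; see Table~\ref{table}.

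\begin{table}[htb]
\caption{Order of the factor gained over the greedy bound for $K_r$-free graphs of maximum degree $d$.}\label{table}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|}\hline
Factor & Parameters & References\\\hline\hline
$\log d/(r\log\log d)$ & $\alpha$, $\chi$ & \cite{Sh95,Joh,Molloy}\\\hline
$\sqrt{\log d/\log r}$ & $\alpha$, $\chi$ & \cite{BGG,BKNP}\\\hline
$\Omega_r(\log d)$ & $\alpha$, $\chi$ & \cite{OAI1,OAI2}\\\hline
$(\log d)/r$ & $\alpha$, fractional $\chi$ & \cite{Kang,DDMNS}\\\hline
$\log d/\log r$ (tight) & $\alpha$, $\chi$ & this paper\\\hline
\end{tabular}
\end{table}

We determine both $c_1(F)$ and $c_2(F)$ up to an absolute constant factor for every non-bipartite graph $F$.

\begin{theorem}\label{thm:general}
For every graph $F$ with $\chi(F)\ge3$,
\[
c_1(F)=\Theta\left(\frac1{\log\chi(F)}\right)\qquad\text{and}\qquad c_2(F)=\Theta(\log\chi(F)),
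\]
where the implied constants are absolute.
\end{theorem}

Thus the question of Anderson, Bernshteyn, and Dhawan has a negative answer in general, and a positive answer for graphs $F$ of any fixed chromatic number.

\subsection{Main results}

For cliques, our bounds require no relation between $r$ and the degree.

\begin{theorem}\label{thm:coloring}
There is an absolute constant $C$ with the following property. Let $r\ge3$, and let $G$ have maximum degree at most $\Delta$, where $\Delta\ge2$. Suppose that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $G$ is $K_r$-free, or
\item $G$ is $F$-free, where $\chi(F)=r$, and $\Delta$ is sufficiently large in terms of $F$.
\end{enumerate}
Then $\chi(G)\le C\Delta\log r/\log\Delta$.
\end{theorem}

For example, a graph with clique number at most $\Delta^{\eps}$ can be colored with $O(\eps\Delta)$ colors, where \cite{BKNP} gives $O(\sqrt\eps\,\Delta)$.

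In a graph of average degree at most $d$, at least half of the vertices have degree at most $2d$. Applying Theorem~\ref{thm:coloring} to the subgraph they induce and taking a largest color class gives the following.

\begin{theorem}\label{thm:iset}
There is an absolute constant $c>0$ with the following property. Let $r\ge3$, and let $G$ have $n$ vertices and average degree at most $d$, where $d\ge2$. Suppose that $G$ is $K_r$-free, or that $G$ is $F$-free with $\chi(F)=r$ and $d$ is sufficiently large in terms of $F$. Then
\[
\alpha(G)\ge c\,\frac{n\log d}{d\log r}.
\]
\end{theorem}

Both theorems are best possible up to the values of $C$ and $c$.

\begin{theorem}\label{thm:construction}
For all integers $d\ge r\ge3$ and $g\ge r$, there is a graph $G$ of maximum degree at most $d$ in which every subgraph on at most $g$ vertices is $(r-1)$-colorable, and which satisfies
\[
\alpha(G)=O\left(\frac{|V(G)|\log d}{d\log r}\right)
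\]
with an absolute implied constant.
\end{theorem}

If $r=\chi(F)$ and $g=|V(F)|$, this graph is $F$-free. Since $\chi(G)\ge|V(G)|/\alpha(G)$, Theorem~\ref{thm:general} follows from the three theorems above. Alon \cite{Alon} proved the bound of Theorem~\ref{thm:iset} under the stronger hypothesis that every neighborhood is $(r-2)$-colorable; our result shows that a bound on the clique number suffices.

\subsection{Notation}

Logarithms are natural, $[n]=\{1,\dots,n\}$, and $0\log0=0$. We write $K_r[t]$ for the complete $r$-partite graph with parts of size $t$, and $N^k[v]$ for the set of vertices within distance $k$ of $v$ in the underlying graph $G$. For a vertex weighting $w$, put $w(S)=\sum_{v\in S}w_v$. Sums such as $\sum_{u,v}$ run over ordered pairs. All implied constants from now on are absolute.

\subsection{Comparison with prior work}

\subsubsection*{Entropy potentials}
We use a potential of the form ``entropy minus edge weight'', as do Davies \cite{Davies} and OpenAI \cite{OAI1}. Sampling vertices while preserving the expected weights of the others goes back to Johansson \cite{Joh}; see also Martinsson and Steiner \cite{MS}.

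\subsubsection*{Controlling triangles}
Two central ideas are taken from \cite{OAI1}. First, weights that cannot be improved satisfy a bound on the edge weight between small sets. Second, this bound allows vertices to be split repeatedly while most triangles are kept. Lemmas~\ref{lem:cross} and~\ref{lem:split} are the versions we need, and the growing sets in the proof of Lemma~\ref{lem:split} also come from \cite{OAI1}. We give full proofs, since we need edge weights and a polynomially small loss.

\subsubsection*{Exchange arguments}
The step from $r$ to $\log r$ comes from Lemma~\ref{lem:soft} and the layered process built around it, which are the main new ingredients. The lemma is inspired by the exchange argument of Erd\H{o}s and Szemer\'edi \cite{ES}, and its proof uses a ratio inequality in the style of Moon and Moser \cite{MM}.

\subsubsection*{From independent sets to colorings}
We follow the scheme of Deng, Tang, and Yang \cite{DTY}: construct a local sampling rule, equalize its inclusion probabilities by Brouwer's theorem, and reduce the degree with the Local Lemma. (They credit the degree reduction to Bowen, M\'ath\'e, and Pikhurko.) We add a lifting construction that makes an unweighted sampling rule sufficient.

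\subsection{Proof overview}

We maintain a weight on each vertex and a \emph{price} on each edge, and use the entropy of the weights minus the total weighted price as a potential. An average price of $\kappa$ leads to an independent set of density about $\log d/(\kappa d)$. Sampling a vertex does not decrease the potential on average, provided that the weight of triangles is small. The ideas of \cite{OAI1} reduce the problem to triangles inside sets of weight $r^{O(1)}$. One could sparsify these sets by reweighting, but the entropy cost of doing so is proportional to $r$.

Instead, we \emph{soften} such a set $B$. Edges inside $B$ may now be violated, at the cost of a factor $r^{-O(1)}$ each, and a very weak repulsion is added between the vertices of $B$. Lemma~\ref{lem:soft} shows that this barely increases the partition function. Hence the violations can be repaired afterwards, at almost no cost, by resampling $B$. A soft edge has price $O(\log r)$, and sampling one of its ends does not change the weight of the other, so it creates no triangle term.

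The difficulty is that the repulsion accumulates, while Lemma~\ref{lem:soft} needs many pairs that do not interact at all. We therefore divide the vertices at random into $r^2$ \emph{layers} and only modify pairs in different layers. Edges inside a layer are never softened. They form an $r^{-2}$ fraction of all edges, so we can give them the price $r^2$, which is enough to handle them by reweighting.

\subsection{Structure of the paper}
After the preliminaries in \S\ref{sec:prelim}, we prove the softening and splitting lemmas in \S\ref{sec:turan}. In \S\ref{sec:coloring} we deduce Theorem~\ref{thm:coloring} from the existence of a local sampling rule. This rule is constructed in \S\ref{sec:iset}, assuming Proposition~\ref{prop:moves}, which is proved in \S\ref{sec:moves}. We prove Theorem~\ref{thm:construction} in \S\ref{sec:construction} and list open problems in \S\ref{sec:remarks}.

\section{Preliminaries}\label{sec:prelim}

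Besides Brouwer's fixed point theorem, we use three standard facts.

\begin{lemma}[Local Lemma]
Suppose each event in a finite family has probability at most $p$ and is mutually independent of all but at most $k\ge1$ of the others. If $4pk\le1$, then with positive probability none of the events occurs.
\end{lemma}

\begin{lemma}[Chernoff bound]
If $X$ is a sum of independent random variables with values in $[0,b]$ and $\E X\le m$, then $\Pr[X\ge2m]\le e^{-m/(3b)}$.
\end{lemma}

We write $H$ for Shannon entropy. The next fact restates the nonnegativity of relative entropy.

\begin{lemma}[Gibbs variational principle]\label{lem:gibbs}
Let $\Pi$ be a nonnegative function on a finite set, with sum $Z>0$. Every random element $X$ of the set satisfies $H(X)+\E\log\Pi(X)\le\log Z$, with equality if $X$ has law $\Pi/Z$.
\end{lemma}

\section{Tur\'an-type results}\label{sec:turan}

Let $r_0$ be a sufficiently large absolute constant. In \S\ref{sec:turan}, \S\ref{sec:iset}, and \S\ref{sec:moves}, we fix integers $r\ge r_0$ and $d\ge r^{500}$, and set
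\begin{equation}\label{eq:parameters}
\lambda_*=d^{-1/2},\qquad a=r^{-110},\qquad \tau=a^6,\qquad \kappa=2\log(1/\tau)+2,\qquad \Lambda=r^2.
\end{equation}
Note that $\kappa=1320\log r+2<\Lambda$.

\subsection{Thin graphs}
Call a probability measure $\mu$ on $V(G)$ \emph{diffuse} if $\mu_v\le d^{-1/4}$ for all $v$. Call $G$ \emph{thin} (with respect to $r$ and $d$) if, for every diffuse $\mu$, the probability that $r$ independent samples from $\mu$ are pairwise adjacent is less than $\exp(-4r^3\sqrt{\log d})$.

\begin{lemma}\label{lem:thin}
Every $K_r$-free graph is thin. If $d$ is sufficiently large in terms of $r$ and $t$, then every $K_r[t]$-free graph is thin.
\end{lemma}

\begin{proof}
The first statement is clear. For the second, consider the probability that mapping the vertices of a pattern graph independently according to $\mu$ gives a homomorphism to $G$. By Jensen's inequality, if one vertex of the pattern is replaced by $t$ nonadjacent twins, the new probability is at least the $t$th power of the old one. So if the probability for $K_r$ is $p$, that for $K_r[t]$ is at least $p^{t^r}$. No homomorphism from $K_r[t]$ is injective, so $p^{t^r}\le(rt)^2d^{-1/4}$. The claim follows for large $d$.
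\end{proof}

\begin{lemma}\label{lem:sparse}
Let $G$ be thin and let $\mu$ be diffuse.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Two independent samples from $\mu$ are distinct and nonadjacent with probability at least $1/(2r^2)$.
\item If $\exp(-4r\sqrt{\log d})\le\eps<1$, there is a set $S$ with $\mu(S)\ge\eps^r$ and $\sum_{u,v\in S:\,uv\in E(G)}\mu_u\mu_v\le2\eps\mu(S)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
With probability at least $1/2$, some two of $r$ samples are not adjacent. So two given samples are not adjacent with probability at least $r^{-2}$. They coincide with probability at most $d^{-1/4}$, which proves (i).

Part (ii) is a form of the sparse subgraph argument of \cite{AEKS}. If it fails, then in every $S$ with $\mu(S)\ge\eps^r$, the vertices $v\in S$ with $\mu(N(v)\cap S)\ge\eps\mu(S)$ have measure at least $\eps\mu(S)$. Applying this to successive common neighborhoods shows that $r$ samples form a clique with probability at least $\eps^{1+2+\dots+r}\ge\eps^{r^2}$. This contradicts thinness.
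\end{proof}

\subsection{Softening}
An \emph{interaction} on a finite set $B$ is a symmetric function $W\colon B\times B\to[0,1]$ with zero diagonal. For $\mu\colon B\to[0,\infty)$, let
\[
Z(W,\mu)=\sum_{X\subseteq B}\ \prod_{v\in X}\mu_v\prod_{\{u,v\}\in\binom X2}W_{uv}.
\]

\begin{lemma}\label{lem:soft}
Let $G$ be a thin graph whose vertices are divided into $r^2$ layers. Let $W,W'$ be interactions on $B\subseteq V(G)$ such that, for distinct $u,v\in B$:
\begin{itemize}
\item if $u,v$ lie in the same layer, then $W'_{uv}=W_{uv}$, and this value is $1$ when $uv\notin E(G)$;
\item if $u,v$ lie in different layers, then $W'_{uv}\le e^{-a}\max\{W_{uv},\tau\}$.
\end{itemize}
Then $Z(W',\mu)\le e^{2a}Z(W,\mu)$ for every $\mu\colon B\to[0,\lambda_*]$.
\end{lemma}

\begin{proof}
Add a point $o$ to $B$, and put $W_{ov}=W_{vo}=1$ for all $v$, including $v=o$. Let $\mathcal M$ be the set of weightings $\nu$ of $B\cup\{o\}$ with $\nu(o)=a$ and $0\le\nu\le\lambda_*$ on $B$. We regard $\mu$ as an element of $\mathcal M$. Put $\widetilde W=\max\{W,\tau\}$, and note that $\mathcal M$ is closed under multiplication by any row of $W$ or $\widetilde W$. Define
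\[
z_k(\nu)=\sum_{x_1,\dots,x_k\in B\cup\{o\}}\ \prod_{p}\nu(x_p)\prod_{p<q}W_{x_px_q},\qquad z_0(\nu)=1.
\]
These numbers are positive. As only $o$ can be repeated in a nonzero term,
\begin{equation}\label{eq:egf}
\sum_{k\ge0}z_k(\mu)/k!=e^aZ(W,\mu).
\end{equation}

\emph{Step 1: a ratio inequality.} Let $Q=8r^6$. We claim that
\begin{equation}\label{eq:ratio}
z_1(\nu)z_k(\nu)\le Q^kz_{k+1}(\nu)\qquad(\nu\in\mathcal M,\ k\ge0).
\end{equation}
First let $k=1$. If $\nu(B)\le a$, then $z_2\ge a^2\ge z_1^2/4$. Otherwise some layer has weight at least $\nu(B)/r^2\ge d^{-1/4}$, so the normalized restriction of $\nu$ to that layer is diffuse. Lemma~\ref{lem:sparse}(i) then gives $z_2\ge\nu(B)^2/(2r^6)\ge z_1^2/Q$.

For general $k\ge1$, fix $x_1,\dots,x_{k-1}$ and apply the case $k=1$ to $\nu\prod_{p<k}W_{x_p,\cdot}$. Summing over $x_1,\dots,x_{k-1}$ with their weights and using Cauchy--Schwarz gives $z_{k+1}z_{k-1}\ge z_k^2/Q$. Hence $z_{k+1}/z_k\ge Q^{-k}z_1$, as claimed.

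\emph{Step 2: hardening one coordinate.} For $\nu\in\mathcal M$ and $i\ge0$, we claim that
\begin{equation}\label{eq:harden}
\sum_{x_1,\dots,x_{i+1}}\ \prod_{p\le i+1}\nu(x_p)\prod_{p<q\le i}W_{x_px_q}\prod_{p\le i}\widetilde W_{x_px_{i+1}}\le(1+\tau Q)^iz_{i+1}(\nu).
\end{equation}
Use $\widetilde W\le W+\tau$ and expand the last product, letting $S\subseteq[i]$ be the set of indices at which $\tau$ is chosen. Fix $x_p$ for $p\in[i]\setminus S$, and put $\nu'=\nu\prod_{p\in[i]\setminus S}W_{x_p,\cdot}$. The sum over the other coordinates is $z_{|S|}(\nu')z_1(\nu')$, which is at most $Q^{|S|}z_{|S|+1}(\nu')$ by \eqref{eq:ratio}. Summing over the fixed coordinates, $S$ contributes at most $(\tau Q)^{|S|}z_{i+1}(\nu)$. This proves \eqref{eq:harden}.

Write $z_k=z_k(\mu)$. Let $z_{k,i}$ be the same sum with $W$ replaced by $\widetilde W$ on every pair of indices not contained in $[i]$. Fix $x_{i+2},\dots,x_k$ and absorb their rows of $\widetilde W$ into the weighting. Then \eqref{eq:harden} gives $z_{k,i}\le e^{\tau Qk}z_{k,i+1}$. Since $\tau Q\le a^5$, we obtain
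\begin{equation}\label{eq:hardenmany}
z_{k,k-j}\le e^{a^5kj}z_k\qquad(0\le j\le k).
\end{equation}

\emph{Step 3: comparison.} Let $z'_k$ be the corresponding sum over $B^k$ with interaction $W'$, so that $Z(W',\mu)=\sum_kz'_k/k!$. By \eqref{eq:egf}, it suffices to show that $z'_k\le e^az_k$. For $k\le a^{-2}$, this follows from $z'_k\le z_{k,0}$ and \eqref{eq:hardenmany}.

Let $k>a^{-2}$. For each tuple choose a most frequent layer, and group the tuples by the set of coordinates lying outside that layer. Suppose this set has size $j$. Then each coordinate differs in layer from at least $j$ others, so at least $kj/2$ pairs carry the factor $e^{-a}$. The other $k-j$ coordinates lie in one layer, where $W'=W$. Therefore
\[
z'_k\le\sum_{j=0}^k\binom kje^{-akj/2}z_{k,k-j}\le(1+e^{-ak/4})^kz_k\le e^az_k,
\]
where the last step uses $ke^{-ak/4}\le a$ for $k>a^{-2}$.
\end{proof}

\subsection{Splitting}
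A \emph{network} consists of a finite set $V$, weights $w\colon V\to(0,1]$, and a symmetric function $A\colon V\times V\to[0,1]$ with zero diagonal. We call $u,v$ \emph{neighbors} if $A_{uv}>0$. For $f\colon V\to[0,1]$, write
\[
|f|=\sum_zw_zf_z,\qquad \deg(v,f)=\sum_zA_{vz}w_zf_z,\qquad \ell(v)=\deg(v,\one),\qquad M=\sum_vw_v\ell(v).
\]
We call $\ell(v)$ the \emph{degree} of $v$. A \emph{triangle} is an ordered triple $(v,y,z)$ of mutual neighbors, and its \emph{mass} is $w_vw_yw_zA_{vy}A_{vz}A_{yz}$. The network is \emph{$x$-spread} if, for every $u$ and every $f$ with $|f|\le e^x$, the neighbors $v$ of $u$ with $\deg(v,f)>x$ have total weight at most $e^{-x}$.

To form a \emph{splitting}, partition the neighborhood of each vertex $v$, and replace $v$ by one copy of weight $w_v$ for each part. Each pair $uv$ of neighbors now joins the copy of $u$ whose part contains $v$ to the copy of $v$ whose part contains $u$, with the same value $A_{uv}$. A triangle is \emph{lost} if, at one of its vertices, the other two lie in different parts. The remaining triangles correspond bijectively to the triangles of the splitting.

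Splitting preserves $M$, and a splitting of a splitting is a splitting. It also preserves being $x$-spread. Indeed, given $f'$ on the copies, let $f_z$ be its maximum over the copies of $z$. Then $|f|\le|f'|$. The neighbors of any copy $v'$ of $v$ are copies of distinct neighbors of $v$, so $\deg(v',f')\le\deg(v,f)$, and the claim follows.

\begin{lemma}\label{lem:split}
Let $L_*$ exceed a suitable absolute constant. Suppose a network has maximum degree at most $L$ and is $x$-spread whenever $L_*^{1/10}\le x\le\sqrt L$. Then it has a splitting of maximum degree at most $L_*$ in which the lost triangles have total mass at most $8L_*^{-1/10}M$.
\end{lemma}

\begin{proof}
We may assume $L>L_*$. Put $\beta=L^{1/10}$. It suffices to find a splitting of maximum degree at most $\sqrt L$ that loses mass at most $7M/\beta$. We can then repeat with $\sqrt L$ in place of $L$ until the degree bound is at most $L_*$, and the losses sum to at most $8L_*^{-1/10}M$.

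Fix $v$. For its neighbors $z$, put $\mu_v(z)=A_{vz}w_z$, and let $e_v(S,S')=\sum_{y\in S,\,z\in S'}\mu_v(y)\mu_v(z)A_{yz}$. Let $P_v$ be the set of neighbors $z$ with $\sum_yA_{zy}\mu_v(y)>\beta$. Since $L\le e^\beta$ and the network is $\beta$-spread, $\mu_v(P_v)\le e^{-\beta}$.

Start with the set $R$ of neighbors outside $P_v$. As long as there is a nonempty $S\subseteq R$ with
\begin{equation}\label{eq:cut}
\mu_v(S)\le\sqrt L\qquad\text{and}\qquad e_v(S,R\setminus S)\le\mu_v(S)/\beta,
\end{equation}
make $S$ a part and remove it from $R$. Let $R_v$ be the final value of $R$, and divide $P_v\cup R_v$ into singletons. Every copy of $v$ then has degree at most $\sqrt L$. The lost mass is at most
\begin{equation}\label{eq:lost}
3\sum_vw_v\left(2e^{-\beta}\ell(v)+2\ell(v)/\beta+\beta\mu_v(R_v)\right).
\end{equation}

To bound the last term, fix $u$ and define
\[
B_0=\{z:A_{uz}\ge L^{-2}\},\qquad B_{i+1}=B_i\cup\{z:\deg(z,\one_{B_i})\ge L^{-2}\}.
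\]
Double counting gives $w(B_0)\le L^3$ and $w(B_{i+1})\le(1+L^3)w(B_i)$. Thus $w(B_k)\le e^{\sqrt L}$ for $k=\lceil L^{1/3}\rceil$.

Suppose $u\in R_v$, and let $S_i=B_i\cap R_v$. Since $\{u\}$ fails \eqref{eq:cut}, we have $\sum_{z\in R_v}A_{uz}\mu_v(z)>1/\beta$. Hence $\ell(u)>1/\beta$ and $\mu_v(S_0)\ge1/\beta-1/L\ge1/(2\beta)$. If $\mu_v(S_i)\le\sqrt L$, then, since $S_i$ fails \eqref{eq:cut},
\[
\mu_v(S_i)/\beta<e_v(S_i,R_v\setminus S_i)\le\beta\mu_v(S_{i+1}\setminus S_i)+1/L.
\]
This gives $\mu_v(S_{i+1})\ge(1+1/(2\beta^2))\mu_v(S_i)$. By the choice of $k$, it follows that $\deg(v,\one_{B_k})\ge\mu_v(S_k)>\sqrt L$.

The set $B_k$ does not depend on $v$. As the network is $\sqrt L$-spread, the vertices $v$ with $u\in R_v$ have weight at most $e^{-\sqrt L}$. Therefore
\[
\sum_vw_v\mu_v(R_v)\le e^{-\sqrt L}\,w(\{u:\ell(u)>1/\beta\})\le\beta e^{-\sqrt L}M,
\]
and \eqref{eq:lost} is at most $7M/\beta$.
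\end{proof}

\section{Coloring graphs with a forbidden subgraph}\label{sec:coloring}

A \emph{local rule of radius $R$} produces a random vertex set $I$ in any graph as follows. The vertices receive independent uniform labels from $[0,1]$. Whether $v\in I$ is then a fixed measurable function of the isomorphism class of the labeled ball of radius $R$ rooted at $v$. In particular, the law of $I$ is invariant under automorphisms. One label can encode countably many independent random variables.

\begin{proposition}\label{prop:local}
Let $r\ge r_0$ and $d\ge r^{500}$ be integers. There is a local rule of radius $d^{55}$ which, in every thin $n$-vertex graph of maximum degree at most $d^2$ and average degree at most $d$, produces an independent set $I$ with
\[
\E|I|\ge\frac{n\log d}{20\kappa d},
\]
where $\kappa=O(\log r)$ is as in \eqref{eq:parameters}.
\end{proposition}

We prove this in \S\ref{sec:iset}. Here we deduce Theorem~\ref{thm:coloring}, beginning with a bound at every vertex.

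\begin{lemma}\label{lem:marginals}
Let $r\ge r_0$ and $D\ge r^{500}$ be integers, and let $G$ have maximum degree at most $D$. Suppose that $G$ is $K_r$-free, or that $G$ is $K_{r-1}[t]$-free and $D$ is sufficiently large in terms of $r$ and $t$. Then there is a random independent set $I$ with
\[
\Pr[v\in I]=\Omega\left(\frac{\log D}{D\log r}\right)\qquad\text{for every }v,
\]
which is a function of independent vertex labels, and for which the event $v\in I$ depends only on the labels within distance $D^{60}$ of $v$.
\end{lemma}

\begin{proof}
Put $d=2D$ and $\delta=\log d/(20\kappa d)$. Let $h\colon V(G)\to\mathbb Z_{\ge0}$. Discard every vertex $v$ that has a neighbor $u$ with $2^{h(u)}\ge4D\cdot2^{h(v)}$. Charging $v$ to $u$ shows that the set $V'$ of remaining vertices carries at least $3/4$ of $\sum_v2^{h(v)}$.

Define a graph $G^h$ on the pairs $(v,s)$ with $v\in V'$ and $s\in\{0,1\}^{h(v)}$. Join $(u,s)$ and $(v,s')$ if $uv\in E(G)$ and one of $s,s'$ is a prefix of the other. The maximum degree of $G^h$ is at most $4D^2=d^2$. An edge $uv$ of $G[V']$ gives $\max\{2^{h(u)},2^{h(v)}\}$ edges, so the average degree is at most $d$.

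If $G$ is $K_r$-free, so is $G^h$. If $G$ is $K_{r-1}[t]$-free, then $G^h$ is $K_r[t]$-free. Indeed, take a vertex $(u,s)$ with $s$ longest in a copy of $K_r[t]$. All strings in the other $r-1$ parts are prefixes of $s$, so those parts project injectively to $G$. In both cases $G^h$ is thin, by Lemma~\ref{lem:thin}.

Apply Proposition~\ref{prop:local} to $G^h$, taking the labels of the copies of $v$ from the label of $v$. Let $I_h$ consist of those $v$ for which $(v,0\cdots0)$ is selected. This set is independent in $G$. Adding the prefixes of a fixed binary string modulo $2$ is an automorphism of $G^h$, so all copies of $v$ are selected with equal probability. Hence
\begin{equation}\label{eq:weighted}
\sum_v2^{h(v)}\Pr[v\in I_h]\ge\frac{3\delta}4\sum_v2^{h(v)}.
\end{equation}
The event $v\in I_h$ depends only on the labels and values of $h$ within distance $d^{55}+1\le D^{60}$ of $v$.

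Let $n=|V(G)|$, and choose $N$ with $2^N>16n/\delta$. For $z\in[0,N]^{V(G)}$, let $h(v)=\lfloor z_v+\xi_v\rfloor$, where the $\xi_v$ are independent and uniform on $[0,1)$. Let $p_v(z)$ be the resulting probability that $v\in I_h$. It is continuous in $z$, since the law of $h$ is. As $|h(v)-z_v|<1$, inequality \eqref{eq:weighted} gives $\sum_v2^{z_v}p_v(z)\ge\frac{3\delta}{16}\sum_v2^{z_v}$.

By Brouwer's theorem, the map that replaces each $z_v$ by the point of $[0,N]$ nearest to $z_v+\delta/8-p_v(z)$ has a fixed point $z$. There, $p_v(z)\le\delta/8$ whenever $z_v>0$. Hence $\frac\delta{16}\sum_v2^{z_v}\le n$, so $z_v<N$ for all $v$. This forces $p_v(z)\ge\delta/8$ for all $v$. Fix this $z$, and include $\xi_v$ in the label of $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coloring}]
Replace $r$ by $\max\{r+1,r_0\}$, which changes $\log r$ by a bounded factor. In case (b), $G$ is now $K_{r-1}[t]$-free for $t=|V(F)|$. We may assume that $\sqrt\Delta\ge r^{10^5}$, since otherwise the greedy bound suffices.

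Let $G'\subseteq G$ have maximum degree at most $\Delta'$, where $\sqrt\Delta\le\Delta'\le\Delta$. We claim that $G'$ has a partial proper coloring with $O(\Delta'\log r/\log\Delta)$ colors in which every vertex has at most $\Delta'/2$ uncolored neighbors. Given the claim, we apply it with fresh colors for $\Delta'=\Delta,\Delta/2,\dots$, and finish greedily with at most $\sqrt\Delta+1$ colors. This proves the theorem.

Put $D=\lceil(\Delta')^{1/200}\rceil$ and $k=\lceil2\Delta'/D\rceil$, and divide $V(G')$ at random into $k$ parts. A given vertex has more than $D$ neighbors in some part with probability at most $ke^{-D/6}$, and this event is mutually independent of all but $(\Delta')^2$ others. By the Local Lemma, we may fix a partition in which every vertex has at most $D$ neighbors in each part.

In each part, take $O(D\log r/\log D)$ independent samples of the set from Lemma~\ref{lem:marginals}, so that each vertex is missed by all of them with probability at most $1/4$. Use independent labels in different parts, and give each sample its own color. This uses the claimed number of colors. The number of uncolored neighbors of a vertex is a sum of $k$ independent variables with values in $[0,D]$, and has mean at most $\Delta'/4$. So it exceeds $\Delta'/2$ with probability at most $e^{-\Delta'/(12D)}$. Each such event is mutually independent of all but $(\Delta')^{2D^{60}+3}$ others. Since $D^{60}=O((\Delta')^{3/10})$, the Local Lemma proves the claim.
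\end{proof}

\section{Independent sets in thin graphs}\label{sec:iset}

In this section we prove Proposition~\ref{prop:local}. Here and in \S\ref{sec:moves}, $G$ is a thin graph of maximum degree at most $d^2$ whose vertices are divided into $r^2$ layers. The parameters are those of \eqref{eq:parameters}.

\subsection{States and moves}
A \emph{state} $s$ consists of a set $U\subseteq V(G)$ of \emph{live} vertices, together with the following data. Each live vertex has an \emph{activity} $\lambda_v\in(0,\lambda_*]$ and a \emph{weight} $w_v\ge0$. Each pair of distinct live vertices has a \emph{price} $J_{uv}\in[0,\Lambda]$, an interaction $W_{uv}$, and one of three types:
\[
\text{\emph{soft}: }W_{uv}=e^{-J_{uv}/2};\qquad
\text{\emph{brittle}: }W_{uv}=0,\ J_{uv}=\kappa;\qquad
\text{\emph{rigid}: }W_{uv}=0,\ J_{uv}=\Lambda.
\]
Brittle and rigid pairs are called \emph{hard}, and we put $J_{vv}=W_{vv}=0$. We require the following.
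\begin{enumerate}[label=\textup{(S\arabic*)}]
\item\label{S1} Within a layer, edges of $G$ are rigid and all other pairs are soft with price $0$.
\item\label{S2} Every brittle pair is an edge of $G$.
\item\label{S3} Pairs at distance greater than $4$ in $G$ are soft with price $0$.
\end{enumerate}
The \emph{potential} of $s$ is
\[
\Phi(s)=\sum_{v\in U}w_v\log\frac{\lambda_v}{w_v}-\frac12\sum_{u,v\in U}J_{uv}w_uw_v-2d^{-3/2}|U|.
\]
For $X\subseteq U$, let $\Pi_s(X)=\prod_{v\in X}\lambda_v\prod_{\{u,v\}\in\binom X2}W_{uv}$, and call $X$ \emph{feasible} if $\Pi_s(X)>0$. The \emph{value} of a random feasible set $X$ is
\[
\Psi_s(X)=H(X)+\E\log\Pi_s(X).
\]

A \emph{move} turns $s$ into a possibly random state $s'$. It has a \emph{reward}, and it can be \emph{undone}, which turns a feasible set $X'$ for $s'$ into a feasible set $X$ for $s$. Unless stated otherwise, the reward is $0$ and $X=X'$. There are four kinds of move centered at a live vertex $v$.

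\begin{enumerate}[label=\textup{(M\arabic*)},itemsep=3pt]
\item \textbf{Deletion.} Remove $v$ from $U$.

\item \textbf{Reweighting.} Replace each $w_u$ by $\xi_uw_u$. Here $\xi$ is a nonnegative random vector taking at most two values, with $\E\xi_u=1$ for all $u$ and $\xi_u=1$ outside $N^8[v]$.

\item \textbf{Softening.} Choose $B\subseteq U\cap N^2[v]$, and modify each pair in $B$ whose vertices lie in different layers. A brittle pair becomes soft with price $2\log(1/\tau)+2a$. A soft pair has its price raised by $2a$, or becomes rigid if its price would exceed $\Lambda$. A rigid pair is unchanged. The reward is $-2a$.

To undo the move, sample $X$ with probability proportional to $\Pi_s(X)$, subject to $X\setminus B=X'\setminus B$.

\item \textbf{Sampling.} This is allowed if $0<w_v\le\lambda_*$. Let $N$ be the set of vertices forming a hard pair with $v$. Toss a coin that shows heads with probability $w_v$. On heads, remove $N\cup\{v\}$ and multiply each remaining activity $\lambda_u$ by $W_{uv}$. On tails, remove $v$ and divide the weights on $N$ by $1-w_v$. The reward is $w_v\log(\lambda_v/w_v)$.

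To undo the move, let $X=X'\cup\{v\}$ on heads and $X=X'$ on tails.
\end{enumerate}
All moves preserve \ref{S1}--\ref{S3}. The \emph{gain} of a move is its reward plus $\E\Phi(s')-\Phi(s)$. For a reweighting, the terms linear in $\xi$ cancel, and the gain is
\begin{equation}\label{eq:reweight}
-\sum_uw_u\E[\xi_u\log\xi_u]-\frac12\sum_{y,z}J_{yz}w_yw_z\operatorname{Cov}(\xi_y,\xi_z).
\end{equation}
Thus a move centered at $v$, its gain, and its undoing involve only data inside $N^8[v]$.

\begin{lemma}\label{lem:undo}
Consider a move from $s$. Suppose that for each outcome $s'$ we are given a random feasible set $X'$, and let $X$ be obtained by undoing the move. Then
\[
\Psi_s(X)-\Phi(s)\ge\textup{gain}+\E\left[\Psi_{s'}(X')-\Phi(s')\right],
\]
where the expectation is over the outcome of the move.
\end{lemma}

\begin{proof}
We must show that $\Psi_s(X)\ge\text{reward}+\E\Psi_{s'}(X')$. For deletion this is an equality, and for reweighting it follows from the concavity of entropy.

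For sampling, $X$ determines the coin, whose entropy is at least $w_v\log(1/w_v)$. Moreover, $\Pi_s(X)$ equals $\lambda_v\Pi_{s'}(X')$ on heads and $\Pi_{s'}(X')$ on tails. The chain rule for entropy gives the claim.

For softening, condition on $X_0=X\setminus B=X'\setminus B$, and note that $\Pi_s(X_0)=\Pi_{s'}(X_0)$. For $u\in B$ put $\mu_u=\lambda_u\prod_{y\in X_0}W_{uy}\le\lambda_*$. Let $W$ and $W'$ denote the old and new interactions on $B$. By the chain rule and Lemma~\ref{lem:gibbs},
\[
\Psi_s(X)-\Psi_{s'}(X')\ge\E\left[\log Z(W,\mu)-\log Z(W',\mu)\right].
\]
This is at least $-2a$ by Lemma~\ref{lem:soft}.
\end{proof}

Call a move \emph{profitable} if its gain is at least $d^{-2}$. The following is proved in \S\ref{sec:moves}.

\begin{proposition}\label{prop:moves}
In every state, at least $d^{-10}|U|$ live vertices are centers of profitable moves.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:local} assuming Proposition~\ref{prop:moves}}
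Put $\rho=\log d/(4\kappa d)$, so that $1/(12d)\le\rho\le d^{-7/8}$. The rule is as follows.

\begin{enumerate}[itemsep=3pt]
\item Assign the vertices to the $r^2$ layers independently and uniformly. In the initial state $s_0$, every vertex is live, with $\lambda_v=\lambda_*$ and $w_v=\rho$. Edges within a layer are rigid, other edges are brittle, and non-edges are soft with price $0$.
\item Perform $T=d^{54}$ rounds. In each round, activate every vertex independently with probability $d^{-41}$. An active vertex is \emph{chosen} if no other active vertex lies within distance $20$. At each chosen vertex that is the center of a profitable move, perform one such move.
\item Delete all remaining live vertices.
\item Starting from the empty set, undo all moves in reverse order. Output the resulting set $I$.
\end{enumerate}
The set $I$ is feasible for $s_0$, and hence independent. The moves in a round involve disjoint balls, so we may regard them as performed one at a time, with the same gains.

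To specify the choice of move, give the vertices independent random priorities. Fix in advance one profitable move, if there is one, for each isomorphism class of rooted ball of radius $8$ equipped with its layers, state, and priority order. The label of a vertex supplies its layer, priority, and activations, as well as the randomness for making and undoing the moves centered there. In a given graph only finitely many states can be reached, so the output is measurable. Each round, forward or backward, increases the range of dependence by a bounded amount. We therefore have a local rule of radius $O(T)\le d^{55}$.

Let $U_T$ be the set of live vertices after round $T$. A ball of radius $20$ has at most $2d^{40}$ vertices, so in each round a vertex is chosen with probability at least $d^{-42}$, independently of the past. By Proposition~\ref{prop:moves}, the expected gain in each round is at least $d^{-54}\E|U_T|$. Thus the expected total gain in step (2) is at least $\E|U_T|$. Each deletion in step (3) has gain at least $-w_v\log(\lambda_v/w_v)\ge-1$. So the expected sum of all gains is nonnegative.

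Let $\omega$ record the layers, priorities, and activations. Condition on $\omega$, apply Lemma~\ref{lem:undo} backwards from the empty state, and average over $\omega$. This gives
\[
H(I\mid\omega)+\E|I|\log\lambda_*\ge\E\Phi(s_0).
\]
The expected initial price of an edge is at most $\kappa+\Lambda/r^2=\kappa+1$, so
\[
\frac{\E\Phi(s_0)}n\ge\rho\log\frac{\lambda_*}\rho-\frac{(\kappa+1)d\rho^2}2-2d^{-3/2}\ge\left(\frac38-\frac17\right)\rho\log d-2d^{-3/2}\ge\frac{\rho\log d}5.
\]
Let $p=\E|I|/n$. By subadditivity and concavity of entropy, $H(I\mid\omega)\le H(I)\le np\log(e/p)$. Hence $p\log(e\lambda_*/p)\ge\frac15\rho\log d$. The left side is increasing for $p\le\lambda_*$, and at $p=\rho/5$ it is at most $\frac15\rho\log(60e\sqrt d)<\frac15\rho\log d$. Therefore $p\ge\rho/5$, as required. \qed

\section{Proof of Proposition~\ref{prop:moves}}\label{sec:moves}

Fix a state, and let $Y$ be the set of live vertices that are not centers of profitable moves. For $f\colon Y\to[0,1]$, write
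\[
|f|=\sum_{z\in Y}w_zf_z,\qquad J(v,f)=\sum_{z\in Y}J_{vz}w_zf_z,\qquad b(f)=\sum_{y,z\in Y:\ yz\text{ brittle}}w_yw_zf_yf_z.
\]
We use the first three kinds of move to show that $Y$ spans few triangles. We then show that sampling is profitable at many vertices.

\subsection{Consequences of having no profitable move}

\begin{lemma}\label{lem:regular}
Every $v\in Y$ satisfies $d^{-2}<w_v<\lambda_*$ and $\sum_{z\in U}J_{vz}w_z<2\log d$.
\end{lemma}

\begin{proof}
Deleting $v$ is not profitable, so $w_v\left(\log(\lambda_*/w_v)-\sum_zJ_{vz}w_z\right)>d^{-3/2}$. This forces $d^{-2}<w_v<\lambda_*$, and then $\sum_zJ_{vz}w_z<\log(\lambda_*/w_v)<2\log d$.
\end{proof}

\begin{lemma}\label{lem:cross}
Let $u\in Y$, let $50\log r\le x\le r\sqrt{\log d}$, and let $|f|\le e^x$. The vertices $v\in Y\cap N^4[u]$ with $J(v,f)>5rx$ have total weight at most $e^{-x}$.
\end{lemma}

\begin{proof}
Suppose not, and let $S_0$ be a minimal set of such vertices with $w(S_0)>e^{-x}$. Then $w(S_0)\le1$, and Lemma~\ref{lem:regular} gives
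\begin{equation}\label{eq:xsmall}
5rx<2\log d.
\end{equation}
Set $f$ to zero on $S_0$ and outside $N^8[u]$. By minimality and \ref{S3}, every $v\in S_0$ still satisfies $J(v,f)\ge5rx-\Lambda e^{-x}\ge5rx-1$.

Some layer meets $S_0$ in weight at least $e^{-x}/r^2\ge e^{-2x}$. By \eqref{eq:xsmall}, the normalized restriction of $w$ to this intersection is diffuse. Lemma~\ref{lem:sparse}(ii) with $\eps=e^{-4x}$, together with \ref{S1}, gives a set $S\subseteq S_0$ with
\[
\sigma:=w(S)\ge e^{-(4r+2)x}\qquad\text{and}\qquad\sum_{y,z\in S}J_{yz}w_yw_z\le2\Lambda e^{-4x}\sigma^2.
\]
Put $\pi=\sigma e^{-3x}$, and consider the following reweighting. With probability $\pi$, let $\xi=1/\pi$ on $S$ and $\xi=1-f$ on $Y\setminus S$. Otherwise, let $\xi=0$ on $S$ and $\xi=1+\pi f/(1-\pi)$ on $Y\setminus S$. Outside $Y$, let $\xi=1$.

For $y,y'\in S$ and $z,z'\in Y\setminus S$, we have
\[
\operatorname{Cov}(\xi_y,\xi_z)=-f_z,\qquad\operatorname{Cov}(\xi_y,\xi_{y'})\le1/\pi,\qquad\operatorname{Cov}(\xi_z,\xi_{z'})\le2\pi f_zf_{z'}.
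\]
Also, $\E[\xi_y\log\xi_y]=\log(1/\pi)\le(4r+5)x$ and $\E[\xi_z\log\xi_z]\le\operatorname{Var}\xi_z\le2\pi f_z$. By \eqref{eq:reweight}, the gain is at least
\[
\sigma(5rx-1)-\sigma(4r+5)x-2\pi e^x-\frac{\Lambda e^{-4x}\sigma^2}\pi-\pi\Lambda e^{2x}\ge\sigma\big((r-5)x-4\big)\ge\sigma.
\]
By \eqref{eq:xsmall}, $\sigma\ge e^{-5rx}\ge d^{-2}$. This is a profitable move centered at $u$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:brittle}
If $u\in Y$ and $f$ is supported on $Y\cap N^2[u]$, then $b(f)\le a(|f|^2+3)$.
\end{lemma}

\begin{proof}
Softening a set $B\subseteq Y\cap N^2[u]$ lowers the price of each brittle pair in $B$ by $2-2a$, and raises every other price in $B$ by at most $2a$. Since this move is not profitable,
\[
b(\one_B)-a\sum_{y,z\in B,\ y\ne z}w_yw_z-2a<d^{-2}\le a.
\]
Put each $z$ in $B$ independently with probability $f_z$, and take expectations.
\end{proof}

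\subsection{Counting triangles}
Let $h_{vz}=1$ if $vz$ is a hard pair, and $h_{vz}=0$ otherwise.

\begin{lemma}\label{lem:triangles}
We have
\[
\sum_{v,y,z\in Y}w_vw_yw_z\,h_{vy}h_{vz}J_{yz}\le\frac12\sum_{y,z\in Y}w_yw_zJ_{yz}.
\]
\end{lemma}

\begin{proof}
Consider the network on $Y$ with weights $w$ and $A=J/\Lambda$. The right side equals $r^2M/2$. By Lemma~\ref{lem:regular}, the maximum degree is at most $\log d$. By Lemma~\ref{lem:cross}, \ref{S3}, and $\Lambda\ge5r$, the network is $x$-spread for $r^5\le x\le\sqrt{\log d}$. Apply Lemma~\ref{lem:split} with $L=\log d$ and $L_*=r^{50}$. Since $h\le J=\Lambda A$, the lost triangles contribute at most $8\Lambda^3r^{-5}M=8rM$ to the left side.

We count the other triples $(v,y,z)$ in the splitting, where each pair of neighbors keeps its type and price. We identify the neighbors of a copy with their originals. Every copy $v'$ has $\ell(v')\le r^{50}$, and $\sum_{v'}w_{v'}\ell(v')=M$.

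\emph{Triples in which $vy$ or $vz$ is rigid.} By symmetry, and at the cost of a factor $2$, suppose $vy$ is rigid. Fix a copy $v'$ of $v$, and let $f$ be the indicator of its hard neighbors. Then $|f|\le\Lambda\ell(v')\le e^x$ for $x=52\log r$. The rigid neighbors $y$ of $v'$ have total weight at most $\ell(v')$. By Lemma~\ref{lem:cross}, they satisfy $J(y,f)\le5rx$ outside a set of weight at most $e^{-x}$. On that set, $J(y,f)\le\Lambda|f|\le\Lambda^2\ell(v')$. These triples therefore contribute at most
\[
2(5rx+\Lambda^2e^{-x})M\le600(r\log r)M.
\]

\emph{Triples in which $vy$ and $vz$ are brittle.} This time, fix a copy $y'$ of $y$. By \ref{S2}, both $v$ and $z$ lie in $N^2[y]$. Let $f_u=A_{yu}$ for the neighbors $u$ of $y'$ that lie in $N^2[y]$, and $f_u=0$ otherwise. Then $h_{vy}J_{yz}\le\Lambda^2f_vf_z$, so $y'$ contributes at most $w_y\Lambda^2b(f)$. As $|f|\le\ell(y')\le r^{50}$, Lemma~\ref{lem:brittle} gives $b(f)\le2r^{-10}$. Trivially $b(f)\le\ell(y')^2$, and so $b(f)\le2r^{-5}\ell(y')$. These triples therefore contribute at most $2\Lambda^2r^{-5}M\le M$.

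The total is at most $(8r+600r\log r+1)M\le r^2M/2$.
\end{proof}

\subsection{Completing the proof}
For $v\in Y$, let
\[
g_v=w_v\left(\frac12\sum_{z\in Y}J_{vz}w_z-\sum_{y,z\in Y}h_{vy}h_{vz}J_{yz}w_yw_z\right).
\]
Lemma~\ref{lem:triangles} gives $\sum_{v\in Y}g_v\ge0$, and Lemma~\ref{lem:regular} gives $g_v\le\lambda_*\log d\le1$.

Call $v\in Y$ \emph{interior} if $U\cap N^4[v]\subseteq Y$. We estimate the gain of sampling an interior vertex $v$, which is allowed by Lemma~\ref{lem:regular}. Let $N$ be its set of hard neighbors.
\begin{itemize}
\item The reward and the removal of $v$ together contribute $w_v\sum_zJ_{vz}w_z+2d^{-3/2}$.
\item The change of activities costs $\frac12w_v\sum_{z\notin N}J_{vz}w_z$.
\item The weights on $N$ are multiplied by a common factor of mean $1$, equal to $0$ with probability $w_v$ and to $1/(1-w_v)$ otherwise. As in \eqref{eq:reweight}, this costs at most $2w_vw(N)+w_v\sum_{y,z\in N}J_{yz}w_yw_z$. Removing $N$ from $U$ on heads only adds to the gain.
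\end{itemize}
Since $J_{vz}\ge4$ for $z\in N$, the gain is at least $g_v+2d^{-3/2}$. The move is not profitable, so $g_v\le-d^{-3/2}$.

Let $m$ be the number of live vertices that are not interior. Each lies within distance $4$ of $U\setminus Y$, so $m\le2d^8|U\setminus Y|$. Moreover,
\[
0\le\sum_{v\in Y}g_v\le m-d^{-3/2}(|U|-m).
\]
Hence $|U|\le2d^{3/2}m\le d^{10}|U\setminus Y|$. This proves Proposition~\ref{prop:moves}, and with it Theorems~\ref{thm:coloring} and~\ref{thm:iset}. \qed

\section{Graphs with small independence number}\label{sec:construction}

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
Put $q=r-1$, $k=\lceil2\log(2d)/\log q\rceil$, and $b=\lfloor d/(4k)\rfloor$. As $d\ge r$, we have $k=O(\log d/\log r)$. If $b=0$, a single vertex has the required properties, so assume $b\ge1$. Then $b\ge d/(8k)$.

Let $m$ be large, and take $n=bm$ vertices. For each vertex $v$ and each $i\in[k]$, independently and uniformly choose $\beta_i(v)\in[m]$ and $\gamma_i(v)\in[q]$. We say that $v$ lies in the \emph{bin} $(i,\beta_i(v))$. Join $u$ and $v$ if $\beta_i(u)=\beta_i(v)$ and $\gamma_i(u)\ne\gamma_i(v)$ for some $i$. The graph is thus a union of $q$-partite graphs, one for each bin.

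For every independent set, there is a map $\phi\colon[k]\times[m]\to[q]$ such that each of its vertices satisfies $\gamma_i(v)=\phi(i,\beta_i(v))$ for all $i$. For fixed $\phi$, the vertices have this property independently with probability $q^{-k}$. So the probability that there is an independent set of size $2m$ is at most
\[
q^{km}\binom n{2m}q^{-2km}\le\left(\frac{eb}2\right)^{2m}(2d)^{-2m},
\]
which tends to $0$ as $m\to\infty$.

Delete all vertices of degree greater than $d$, and all vertices lying on a cycle of length at most $2g$ in the incidence graph of vertices and bins. The expected degree is at most $kb\le d/4$, so at most $n/4$ vertices are deleted for the first reason in expectation. The expected number of incidence cycles of length $2j$ is at most $n^j(km)^jm^{-2j}=(bk)^j$, which does not depend on $m$. By Markov's inequality, for large $m$ there is an outcome with no independent set of size $2m$ in which at least $n/2$ vertices remain. The remaining graph $G$ has maximum degree at most $d$, and
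\[
\frac{\alpha(G)}{|V(G)|}\le\frac4b\le\frac{32k}d.
\]

Finally, let $S\subseteq V(G)$ with $|S|\le g$. The incidence graph between $S$ and the bins is a forest. Hence the bins can be ordered so that each shares at most one vertex of $S$ with the union of the earlier ones. The $q$-colorings of the bins can then be combined by permuting colors, so $G[S]$ is $q$-colorable.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Our absolute constants are large, and we have not tried to optimize them. For $3$-colorable $F$, the bounds $c_1(F)\ge1$ of \cite{DJM} and $c_2(F)\le1$ of \cite{DTY} remain sharper than ours. Theorem~\ref{thm:construction} shows that these bounds fail once $\chi(F)$ is large. We do not know the smallest chromatic number at which they fail, nor whether they hold for $K_4$.

Theorem~\ref{thm:coloring} concerns ordinary colorings only, since the argument in \S\ref{sec:coloring} uses fresh colors each time the degree is halved. The bound $O_r(\Delta/\log\Delta)$ holds for correspondence coloring \cite{OAI2}, and we expect the dependence on $r$ to be the same there.

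\begin{conjecture}
Every $K_r$-free graph of maximum degree $\Delta\ge2$ has correspondence chromatic number $O(\Delta\log r/\log\Delta)$, with an absolute implied constant.
\end{conjecture}

It is also natural to ask whether the factor $1/r$ in the local demand theorem of \cite{DDMNS} can be replaced by $1/\log r$.

\end{document}
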